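\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Id}{\mathbb{I}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\Exp}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{result}{Result}

\title{Matrix hypercontractivity, commutators and influences:\\ the quantum KKL theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the quantum Kahn--Kalai--Linial (KKL) conjecture of Montanaro and Osborne: every Hermitian unitary $U$ on $n$ qubits has a qubit of influence $\Omega(\Var(U)\log(n)/n)$. The conjecture is about $L^2$ influences, whereas earlier quantum KKL theorems concern $L^p$ influences with $p<2$. Our theorem holds for qudits of any dimension $r$, where it gives the optimal bound $\Omega(\Var(U)\log_r(n)/n)$. The main tool is a commutator inequality for operators with small influences, which we derive from the hypercontractive inequality of Arunachalam and Doriguello for matrix-valued functions over $\Z_r$. We also show that a Hermitian unitary of total influence $I$ has variance at most $\varepsilon$ once a suitable set of $r^{O(I/\varepsilon)}$ qudits is traced out. In contrast, the two usual strengthenings of the KKL theorem, Friedgut's junta theorem and Talagrand's influence inequality, are false for quantum $L^2$ influences.
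\end{abstract}

\section{Introduction}

This paper is about \emph{influences}, a basic notion in the analysis of Boolean functions, and their extension to \emph{quantum Boolean functions}.

The \emph{influence} of the $j$th variable on $f:\{0,1\}^n\to\{\pm1\}$ is the probability that flipping this variable changes $f$. The Poincar\'e inequality shows that some influence is at least $\Var(f)/n$. Kahn, Kalai, and Linial~\cite{KKL} improved this to the optimal $\Omega(\Var(f)\log(n)/n)$. Their proof brought hypercontractivity into theoretical computer science, and the extra logarithm lies behind many results on collective coin flipping, sharp thresholds and hardness of approximation (see~\cite{OD}).

\emph{Quantum Boolean functions} were introduced in 2008 by Montanaro and Osborne~\cite{MO}. They are the operators $U$ on $n$ qubits with $U=U^\dagger$ and $U^2=\Id$, that is, the two-outcome projective measurements. The diagonal ones are the classical Boolean functions. Let $d_jU$ be the part of the Pauli expansion of $U$ that acts non-trivially on qubit $j$. The influence of this qubit is $\Inf_j(U)\triangleq\|d_jU\|_2^2$, in the normalized Hilbert--Schmidt norm. Montanaro and Osborne extended several classical theorems to this setting, hypercontractivity among them. They conjectured that every traceless quantum Boolean function has a qubit of influence $\Omega(\log(n)/n)$, and verified this in special cases.

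Later progress was made by changing the notion of influence. Rouz\'e, Wirth, and Zhang~\cite{RWZ} proved a KKL theorem for the $L^1$ influences $\|d_jU\|_1$. Blecher, Gao, and Xu~\cite{BGX} gave dimension-free and higher-order versions, and Jiao, Lin, Luo, and Zhou~\cite{JLLZ} treated $L^p$ influences with $1\le p<2$. These theorems do not imply the conjecture. For instance, $\|d_jU\|_1\geq\log(n)/n$ only gives $\Inf_j(U)\geq\log^2(n)/n^2$. To our knowledge, the best general bound on the largest $L^2$ influence has remained $\Omega(\Var(U)/n)$.

There is also a reason to doubt the conjecture. Its analogue for fermions is false~\cite{JLZ}: if $\gamma_1,\dots,\gamma_n$ are anticommuting Hermitian unitaries, then $n^{-1/2}\sum_j\gamma_j$ is a Hermitian unitary on which each $\gamma_j$ has influence $1/n$. Since hypercontractivity holds for fermions~\cite{CL}, a proof has to use some further property of qubits. This suggests the following question: \emph{can an operator on qubits make use of anticommutation when all of its influences are small?}

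\subsection{Our results}

We show that it cannot, in a sense strong enough to prove the conjecture. We work throughout with $n$ qudits of dimension $r\geq2$. We write $\tau$ for the normalized trace, $\Var(A)\triangleq\|A-\tau(A)\Id\|_2^2$ for the variance, and $\Inf(A)\triangleq\sum_j\Inf_j(A)$ for the total influence.

\begin{result}[Theorem~\ref{thm:main}, Corollary~\ref{cor:kkl}]\label{res:kkl}
Let $U$ be a quantum Boolean function on $n$ qudits. If all influences of $U$ are at most $\delta\in(0,1)$, then $\Inf(U)\geq\Var(U)\log_r(1/\delta)/2000$. Consequently, every quantum Boolean function satisfies
\[
\max_{j\in[n]}\Inf_j(U)\geq\frac{\Var(U)\log_r n}{4000\,n}.
\]
\end{result}

The case $r=2$ is the conjecture of Montanaro and Osborne. The dependence on both $n$ and $r$ is optimal (Remark~\ref{rem:tight}). The first inequality also extends to projective measurements with any number of outcomes (Corollary~\ref{cor:pvm}). In the rest of the introduction we describe our main tool, explain how it gives Result~\ref{res:kkl}, and discuss how far that result can be strengthened.

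\subsection{A commutator inequality (over large alphabets)}

\paragraph{Matrix hypercontractivity.} The $2$-uniform convexity of Schatten norms, due to Ball, Carlen, and Lieb~\cite{BCL}, can be applied one coordinate at a time to bound the Fourier coefficients of a matrix-valued function. Ben-Aroya, Regev, and de Wolf~\cite{BRW} did this over the Boolean cube. Arunachalam and Doriguello~\cite{AD} did it over $\Z_r^n$, and applied the resulting inequality to streaming algorithms and locally decodable codes. We apply their inequality to the function on $\Z_r^{2n}$ that conjugates a fixed operator by the Weyl operators. This bounds the $2$-norm of a product of two low-degree operators, where the \emph{degree} is the largest number of qudits touched by a term of the Weyl expansion.

\paragraph{From products to commutators.} The product bound depends only on degrees and $2$-norms, and both are preserved by partial transposition. We can therefore turn $AB$ into $BA$ by reversing the order of multiplication one qudit at a time, and control every intermediate step. The change made in step $j$ is traceless on qudit $j$, so the $n$ changes add up almost as orthogonal vectors do. This is the property that fermions lack.

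\begin{result}[Theorem~\ref{thm:lowdeg}]\label{res:comm}
If $A$ and $B$ are operators of degree at most $k$ on $n$ qudits, then
\[
\|AB-BA\|_2^2\leq r^{O(k)}\sum_{j=1}^n\Inf_j(A)\Inf_j(B).
\]
\end{result}

The intuition that low-degree operators with small influences behave like commuting Gaussians is familiar from the invariance principle of Qin and Yao~\cite{QY}. We do not use that principle.

\subsection{Application: the quantum KKL theorem}

The classical proof rests on the fact that $d_jf$ takes values in $\{0,\pm1\}$. A derivative of small norm therefore has small support, and hypercontractivity says that noise destroys it. For operators this fails. The quantum Boolean function $\cos\theta\,X\otimes\Id+\sin\theta\,Z\otimes Z$ has the derivative $\sin\theta\,Z\otimes Z$, which has full rank however small $\theta>0$ is.

Our replacement comes from differentiating $U^2=\Id$. This shows that $U$ \emph{anticommutes} with $d_jU$, up to an error that is quadratic in $d_jU$ and can be handled as in the classical proof. On the other hand, Result~\ref{res:comm} suggests that $U$ nearly \emph{commutes} with a noisy copy of $d_jU$. An operator that anticommutes with $U$ is orthogonal to one that commutes with $U$. So $d_jU$ is nearly orthogonal to its noisy copy, which is the conclusion we need.

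The remaining difficulty is that $U$ need not have low degree, and truncating it destroys the bound on its operator norm. Theorem~\ref{thm:smooth} deals with this by choosing a different truncation of $U$ for each range of degrees of the noisy derivative. The truncation errors are controlled by a gradient estimate for the noise semigroup. The use of the semigroup and of such estimates follows~\cite{CEL,RWZ}.

\subsection{Juntas and Talagrand's inequality}

The classical KKL theorem has two well-known strengthenings. Friedgut~\cite{Fri} showed that a Boolean function of total influence $I$ is $\varepsilon$-close to a function of $2^{O(I/\varepsilon)}$ variables. Talagrand~\cite{Tal} showed that $\Var(f)=O\big(\sum_j\Inf_j(f)/\ln(e/\Inf_j(f))\big)$. Both have quantum versions that involve the $L^1$ influences~\cite{MO,RWZ}. We show that the $L^1$ influences cannot be removed from them, and we identify a consequence of Friedgut's theorem that does survive.

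\begin{result}[Corollary~\ref{cor:junta}, Theorems~\ref{thm:friedgut} and~\ref{thm:talagrand}]
For every quantum Boolean function $U$ and every $\varepsilon\in(0,1]$, there are $r^{O(\Inf(U)/\varepsilon)}$ qudits whose removal by normalized partial trace leaves variance at most $\varepsilon$. However, there are traceless quantum Boolean functions on qubits
\begin{enumerate}
\item with total influence at most $5$ that are far from every operator acting on fewer than half of the qubits;
\item with $\sum_j\Inf_j(U)/\ln(e/\Inf_j(U))$ arbitrarily small.
\end{enumerate}
\end{result}

Counterexamples to some other quantum estimates can be found in~\cite{SVZ}.

\subsection{Future work}

\emph{\textbf{1.} Noise sensitivity.} Classically, $\sum_j\Inf_j(f)^2\to0$ implies that $f$ is noise sensitive~\cite{BKS}. Is this true for quantum $L^2$ influences? Our estimates are relative to the total influence, and do not decide this.

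\emph{\textbf{2.} Operators of small total influence.} The first counterexample above is a one-qubit operator rotated by an angle that varies slowly with the other qubits. Is every quantum Boolean function of bounded total influence close to a slowly rotated junta?

\emph{\textbf{3.} Constants and other states.} We have not optimized our constants. Is the best constant in Result~\ref{res:kkl} the classical one? Does the result hold when $\tau$ is replaced by a general product state?

\section{Preliminaries}

Let $[n]\triangleq\{1,\dots,n\}$ and $\omega\triangleq e^{2\pi i/r}$. It will be useful to allow an \emph{ancilla} of arbitrary dimension $m\geq1$, which we call system $0$. So we work in $\M\triangleq\C^{m\times m}\otimes(\C^{r\times r})^{\otimes n}$, and $m=1$ is the setting of the introduction. Let $\tau$ be the trace on $\M$ with $\tau(\Id)=1$. We put $\langle A,B\rangle\triangleq\tau(A^\dagger B)$, $\|A\|_p\triangleq\tau(|A|^p)^{1/p}$ and $[A,B]\triangleq AB-BA$, and write $\|A\|_\infty$ for the operator norm. These norms satisfy H\"older's inequality.

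For $j\in\{0\}\cup[n]$, let $E_j$ be the map that sends the $j$th factor $a_j$ of a product operator to the identity times the normalized trace of $a_j$. The maps $E_j$ are commuting orthogonal projections. Each is an average of unitary conjugations, and hence contracts every $p$-norm. If $B=E_jB$, then $E_j(BA)=B\,E_j(A)$ and $E_j(AB)=E_j(A)B$. We write $E_J\triangleq\prod_{j\in J}E_j$. For $j\in[n]$, let
\[
d_j\triangleq\mathrm{id}-E_j,\qquad\Inf_j(A)\triangleq\|d_jA\|_2^2,\qquad\Inf(A)\triangleq\sum_{j\in[n]}\Inf_j(A).
\]
The ancilla is not counted in $\Inf(A)$, nor in any of the following definitions.

The map $L\triangleq\sum_{j\in[n]}d_j$ has eigenvalues $0,1,\dots,n$. Let $A^{=k}$ be the component of $A$ with eigenvalue $k$. For real $k\geq0$, let $A^{\leq k}$ and $A^{>k}$ be the corresponding sums of components. We say that $A$ has \emph{degree at most $k$} if $A=A^{\leq k}$. The degree of a product is at most the sum of the degrees. Since $\Inf(A)=\sum_kk\|A^{=k}\|_2^2$, for every $D>0$ we have
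\begin{equation}\label{eq:tail}
\|A^{>D}\|_2^2\leq\Inf(A)/D.
\end{equation}
The \emph{noise semigroup} is $T_t\triangleq e^{-tL}=\prod_{j\in[n]}\big(e^{-t}\mathrm{id}+(1-e^{-t})E_j\big)$ for $t\geq0$. It is unital and completely positive, so Kadison's inequality $(T_tA)^2\preceq T_t(A^2)$ holds for Hermitian $A$.

We use the following hypercontractive inequality. It is homogeneous in the Schatten norm, so the normalization of the trace does not matter.

\begin{fact}[\cite{AD}]\label{fact:AD}
Let $p\in[1,2]$ and $\zeta\triangleq\frac1{r-1}\sum_{\ell=1}^{r-1}(p-1)^\ell$. Let $f(x)=\sum_{S\in\Z_r^N}\widehat f(S)\,\omega^{S\cdot x}$ be a function on $\Z_r^N$ whose values are square matrices. Then
\[
\sum_{S\in\Z_r^N}\zeta^{|S|}\|\widehat f(S)\|_p^2\leq\Big(\Exp_{x\sim\Z_r^N}\|f(x)\|_p^p\Big)^{2/p},
\]
where $|S|$ is the number of non-zero entries of $S$.
\end{fact}

We also need a product rule and a gradient estimate. Both are standard (compare~\cite{RWZ}), and we include their proofs.

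\begin{lemma}\label{lem:gradient}
Let $A\in\M$ be Hermitian.
\begin{enumerate}
\item For every $j\in[n]$,
\begin{equation}\label{eq:leibniz}
A(d_jA)+(d_jA)A-d_j(A^2)=(d_jA)^2+E_j\big((d_jA)^2\big).
\end{equation}
\item If $\|A\|_\infty\leq1$ and $t>0$, then $\sum_{j\in[n]}(d_jT_tA)^2\preceq\Id/t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $A=B+C$ with $B=E_jA$ and $C=d_jA$. Then $AC+CA=BC+CB+2C^2$, while $d_j(A^2)=BC+CB+C^2-E_j(C^2)$. Subtracting gives \eqref{eq:leibniz}.

For the second item, let $A_s\triangleq T_{t-s}A$ for $s\in[0,t]$. By \eqref{eq:leibniz} and Kadison's inequality,
\[
\frac{d}{ds}T_s(A_s^2)=T_s\big(A_s(LA_s)+(LA_s)A_s-L(A_s^2)\big)\succeq\sum_jT_s\big((d_jA_s)^2\big)\succeq\sum_j(d_jT_tA)^2.
\]
Integrating over $s$ gives $t\sum_j(d_jT_tA)^2\preceq T_t(A^2)-(T_tA)^2\preceq\Id$.
\end{proof}

\section{Commutator Inequality}

We first bound products of low-degree operators, then their commutators, and finally we remove the assumption on the degree.

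\subsection{From matrix hypercontractivity to products}

Hypercontractivity of the noise semigroup is studied in~\cite{MO,King} for qubits and in~\cite{DGOYZ} for qudits. The next lemma has cruder constants, but it follows directly from Fact~\ref{fact:AD} and covers the two regimes we need, namely $q$ large and $q$ close to $2$.

\begin{lemma}\label{lem:hyper}
Let $2\leq q<\infty$. If $B=E_0B$ has degree at most $k$, then
\[
\|B\|_q\leq\min\big\{r(q-1),\,(q-1)^r\big\}^k\,\|B\|_2.
\]
\end{lemma}
\begin{proof}
We may assume that $m=1$. Let $X|c\rangle=|c+1\rangle$ and $Z|c\rangle=\omega^c|c\rangle$ for $c\in\Z_r$. The Weyl operators $X^aZ^b\triangleq\bigotimes_jX^{a_j}Z^{b_j}$, for $a,b\in\Z_r^n$, form an orthonormal basis of $\M$ consisting of unitaries. Each is an eigenvector of $L$, whose eigenvalue is the number of $j$ with $(a_j,b_j)\neq(0,0)$. Given $A=\sum_{a,b}\widehat A(a,b)X^aZ^b$, define a function on $\Z_r^{2n}$ by
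\[
f(x,y)\triangleq(Z^xX^{-y})A(Z^xX^{-y})^\dagger=\sum_{a,b}\widehat A(a,b)X^aZ^b\,\omega^{a\cdot x+b\cdot y}.
\]
For every $p$ we have $\|f(x,y)\|_p=\|A\|_p$ and $\|\widehat f(a,b)\|_p=|\widehat A(a,b)|$. If $X^aZ^b$ has degree at most $k$, then $(a,b)$ has at most $2k$ non-zero entries. Fact~\ref{fact:AD} with $p=q/(q-1)$ therefore gives $\|A^{\leq k}\|_2\leq\zeta^{-k}\|A\|_p$. By duality,
\[
\|B\|_q=\max_{\|A\|_p=1}|\langle A,B\rangle|=\max_{\|A\|_p=1}|\langle A^{\leq k},B\rangle|\leq\zeta^{-k}\|B\|_2.
\]
Finally, $\zeta\geq\max\{(p-1)/r,(p-1)^r\}$ and $p-1=1/(q-1)$.
\end{proof}

We shall multiply operators of very different degrees, so we need a bound that grows slowly in the larger degree. For real $k,D\geq1$, define
\[
h(k,D)\triangleq k^{7/8}D^{1/8}.
\]

\begin{lemma}\label{lem:product}
Let $k,D\geq1$. If $A\in\M$ has degree at most $D$ and $B=E_0B$ has degree at most $k$, then $\|AB\|_2\leq r^{11h(k,D)}\|A\|_2\|B\|_2$.
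\end{lemma}
\begin{proof}
Expand $A=\sum_\alpha e_\alpha\otimes A_\alpha$ in an orthonormal basis $\{e_\alpha\}$ of the operators on the ancilla. Then $\|AB\|_2^2=\sum_\alpha\|A_\alpha B\|_2^2$ and $\|A\|_2^2=\sum_\alpha\|A_\alpha\|_2^2$, so we may assume that $m=1$.

Let $\kappa\triangleq\min\{k,D\}$, $\lambda\triangleq\max\{k,D\}/\kappa$ and $\epsilon\triangleq1/(r\lambda)$. We use H\"older's inequality with exponent $2+\epsilon$ on the factor with the larger degree bound, and exponent $2+4/\epsilon$ on the other factor. By Lemma~\ref{lem:hyper},
\[
\|AB\|_2\leq(1+\epsilon)^{r\lambda\kappa}\big(r(1+4r\lambda)\big)^\kappa\|A\|_2\|B\|_2\leq(5er^2\lambda)^\kappa\|A\|_2\|B\|_2.
\]
Since $5e\leq r^4$, we have $\log_r(5er^2\lambda)\leq6+\log_2\lambda\leq11\lambda^{1/8}$. The lemma follows because $\kappa\lambda^{1/8}\leq h(k,D)$.
\end{proof}

\subsection{Commutators of low-degree operators}

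\begin{theorem}\label{thm:lowdeg}
Let $k,D\geq1$ and $h\triangleq h(k,D)$. If $A\in\M$ has degree at most $D$ and $B=E_0B$ has degree at most $k$, then
\[
\|[A,B]\|_2^2\leq4(D+k)\,r^{22h}\sum_{j=1}^n\Inf_j(A)\Inf_j(B).
\]
In particular, if $\Inf_j(A)\leq\delta$ for all $j\in[n]$, then $\|[A,B]\|_2\leq\sqrt\delta\,r^{18h}\|B\|_2$.
\end{theorem}
\begin{proof}
For $0\leq j\leq n$, let $\Theta_j$ be the partial transpose on qudits $1,\dots,j$, and define the bilinear product
\[
A\circ_jB\triangleq\Theta_j\big(\Theta_j(A)\,\Theta_j(B)\big).
\]
The map $\Theta_j$ preserves the $2$-norm and commutes with every $E_i$, so it also preserves degrees. Hence the bound of Lemma~\ref{lem:product} holds for $\circ_j$ in place of the usual product.

On product operators, $\circ_j$ multiplies the factors $1,\dots,j$ in reverse order. As $B$ acts trivially on the ancilla, $A\circ_0B=AB$ and $A\circ_nB=BA$. Therefore
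\[
[A,B]=\sum_{j=1}^n\Delta_j(A,B),\qquad\text{where}\quad\Delta_j(A,B)\triangleq A\circ_{j-1}B-A\circ_jB.
\]
For product operators $a=a_0\otimes a_1\otimes\dots\otimes a_n$ and $b=\Id\otimes b_1\otimes\dots\otimes b_n$,
\[
\Delta_j(a,b)=a_0\otimes\bigotimes_{1\leq i<j}b_ia_i\otimes[a_j,b_j]\otimes\bigotimes_{i>j}a_ib_i.
\]
The commutator $[a_j,b_j]$ is traceless, and it does not change when scalars are subtracted from $a_j$ and $b_j$. By bilinearity,
\[
d_j\Delta_j(A,B)=\Delta_j(A,B)=\Delta_j(d_jA,d_jB).
\]
The second equality and Lemma~\ref{lem:product} give $\|\Delta_j(A,B)\|_2\leq2r^{11h}\|d_jA\|_2\|d_jB\|_2$.

Now let $F\triangleq[A,B]$. It has degree at most $D+k$, so $\Inf(F)\leq(D+k)\|F\|_2^2$. The first equality and Cauchy--Schwarz give
\[
\|F\|_2^2=\sum_j\langle d_jF,\Delta_j(A,B)\rangle\leq\sqrt{D+k}\,\|F\|_2\Big(\sum_j\|\Delta_j(A,B)\|_2^2\Big)^{1/2},
\]
which proves the first statement. For the second, use $\Inf(B)\leq k\|B\|_2^2$. Since $D\leq h^8$, $k\leq h^2$ and $1\leq h\leq2^h$, we have $4(D+k)k\leq8h^{10}\leq r^{13h}$, and $22+13\leq2\cdot18$.
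\end{proof}

Result~\ref{res:comm} is the case $m=1$ and $D=k$.

\subsection{Removing the assumption on the degree}

We now show that a bounded operator with small influences nearly commutes with its own noisy derivatives. For $\delta\in(0,1)$ we write
\begin{equation}\label{eq:Lambda}
\Lambda\triangleq\frac{\log_r(1/\delta)}{216},\qquad\text{so that}\quad\delta=r^{-216\Lambda}.
\end{equation}

\begin{theorem}\label{thm:smooth}
Let $A\in\M$ be Hermitian with $\|A\|_\infty\leq1$, and suppose that $\Inf_j(A)\leq\delta$ for all $j\in[n]$, where $\delta\in(0,1)$. Let $t>0$ and $G_i\triangleq d_iT_tE_0A$ for $i\in[n]$. Then
\[
\sum_{i=1}^n\|[A,G_i]\|_2^2\leq\Big(\frac{22}{(t\Lambda)^4}+4\sqrt\delta\Big)\Inf(A).
\]
\end{theorem}
\begin{proof}
Write $I\triangleq\Inf(A)$, $u\triangleq t\Lambda$, $F_i\triangleq[A,G_i]$ and $\Phi\triangleq\sum_i\|F_i\|_2^2$. For integers $b\geq0$, define
\[
k_b\triangleq\frac{b+1}{t},\qquad D_b\triangleq\frac{u^8e^{-b}}{t},\qquad G_{i,b}\triangleq\sum_{b/t<k\leq k_b}G_i^{=k}.
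\]
Since $G_i^{=0}=0$, we have $G_i=\sum_bG_{i,b}$, with finitely many non-zero terms. Moreover,
\begin{equation}\label{eq:block}
\sum_i\|G_{i,b}\|_2^2=\sum_{b/t<k\leq k_b}ke^{-2tk}\|(E_0A)^{=k}\|_2^2\leq e^{-2b}I.
\end{equation}
In the commutator with the $b$th block we truncate $A$ at degree $D_b$. This splits $\Phi$ into two sums:
\[
\Phi=\sum_b\sum_i\big\langle F_i,[A^{\leq D_b},G_{i,b}]\big\rangle+\sum_b\sum_i\big\langle F_i,[A^{>D_b},G_{i,b}]\big\rangle.
\]

\textbf{Sum I} (low degrees). If $k_b<1$, then $G_{i,b}=0$. If $D_b<1$, then $A^{\leq D_b}$ acts only on the ancilla and commutes with $G_{i,b}$. In all other cases Theorem~\ref{thm:lowdeg} applies, because truncation does not increase influences. We have
\[
h(k_b,D_b)=\Lambda\big((b+1)^7e^{-b}\big)^{1/8}\leq\Lambda\,(7^7e^{-6})^{1/8}\leq3\Lambda,
\]
so $\|[A^{\leq D_b},G_{i,b}]\|_2\leq\sqrt\delta\,r^{54\Lambda}\|G_{i,b}\|_2=\delta^{1/4}\|G_{i,b}\|_2$. By Cauchy--Schwarz and \eqref{eq:block}, the first sum has absolute value at most
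\[
\sum_{b\geq0}\sqrt\Phi\;\delta^{1/4}e^{-b}\sqrt I\leq2\delta^{1/4}\sqrt{\Phi I}\leq\frac\Phi2+2\sqrt\delta\,I.
\]

\textbf{Sum II} (high degrees). Lemma~\ref{lem:gradient}, applied to $E_0A$, gives $\sum_iG_i^2\preceq\Id/t$. Since $A$ and $G_i$ are Hermitian, $F_i$ is anti-Hermitian, and
\[
\sum_iF_iF_i^\dagger=\sum_iF_i^\dagger F_i\preceq2\sum_i\big(G_iA^2G_i+AG_i^2A\big)\preceq\frac4t\,\Id.
\]
Hence, for every $R\in\M$, both $\sum_i\|F_i^\dagger R\|_2^2$ and $\sum_i\|RF_i^\dagger\|_2^2$ are at most $4\|R\|_2^2/t$. By cyclicity of the trace and Cauchy--Schwarz, for all $Y_1,\dots,Y_n\in\M$,
\[
\Big|\sum_i\langle F_i,[R,Y_i]\rangle\Big|=\Big|\sum_i\tau\big((F_i^\dagger R-RF_i^\dagger)Y_i\big)\Big|\leq\frac4{\sqrt t}\,\|R\|_2\Big(\sum_i\|Y_i\|_2^2\Big)^{1/2}.
\]
Take $R=A^{>D_b}$ and $Y_i=G_{i,b}$. By \eqref{eq:tail} and \eqref{eq:block}, the second sum has absolute value at most
\[
\sum_{b\geq0}\frac4{\sqrt t}\sqrt{\frac I{D_b}}\;e^{-b}\sqrt I=\frac{4I}{u^4}\sum_{b\geq0}e^{-b/2}\leq\frac{11I}{u^4}.
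\]

Adding the two bounds gives $\Phi\leq\Phi/2+2\sqrt\delta\,I+11I/u^4$, which is the claim.
\end{proof}

\section{The Quantum KKL Theorem}

\subsection{The main inequality}

We prove the main inequality in the presence of an ancilla, which is traced out on the left-hand side. The bound does not depend on the dimension of the ancilla or on how $U$ acts on it.

\begin{theorem}\label{thm:main}
Let $U\in\M$ satisfy $U=U^\dagger$ and $U^2=\Id$. Suppose that $\Inf_j(U)\leq\delta$ for all $j\in[n]$, where $\delta\in(0,1)$. Then
\[
\Var(E_0U)\leq\frac{2000\,\Inf(U)}{\log_r(1/\delta)}.
\]
\end{theorem}
\begin{proof}
Let $I\triangleq\Inf(U)$ and $W\triangleq E_0U$, and let $\Lambda$ be as in \eqref{eq:Lambda}. For $t>0$, put $C_i\triangleq d_iU$, $G_i\triangleq d_iT_tW$ and
\[
\mathcal E(t)\triangleq\sum_{i=1}^n\tau(C_iG_i)=\langle W,LT_tW\rangle=\sum_{k\geq1}ke^{-tk}\|W^{=k}\|_2^2.
\]
Since $W^{=0}=\tau(U)\Id$, the last expression shows that
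\begin{equation}\label{eq:integral}
0\leq\mathcal E(t)\leq I\qquad\text{and}\qquad\int_0^1\mathcal E(t)\,dt=\sum_{k\geq1}(1-e^{-k})\|W^{=k}\|_2^2\geq\frac{\Var(W)}2.
\end{equation}

We now use $U^2=\Id$. It gives $d_i(U^2)=0$, so \eqref{eq:leibniz} becomes
\[
UC_i+C_iU=Q_i,\qquad\text{where}\quad Q_i\triangleq C_i^2+E_i(C_i^2).
\]
Multiplying on the left by $U$ gives $C_i+UC_iU=UQ_i$. Multiply this by $G_i$ and take the trace. Since $UG_iU=G_i-U[U,G_i]$, we obtain the identity
\begin{equation}\label{eq:key}
2\tau(C_iG_i)=\tau(UQ_iG_i)+\tau\big(C_iU[U,G_i]\big).
\end{equation}
We bound the two terms on the right separately.

\textbf{The quadratic term.} We have $\|C_i\|_\infty\leq2$, and hence $\|C_i\|_4^4\leq4\|C_i\|_2^2\leq4\delta$. As $E_i$ contracts every $p$-norm,
\[
\|Q_i\|_2\leq4\|C_i\|_2\qquad\text{and}\qquad\|Q_i\|_{4/3}\leq2\|C_i\|_2\|C_i\|_4\leq3\delta^{1/4}\|C_i\|_2.
\]
Split $G_i=T_tE_0C_i$ at degree $\Lambda$. By Lemma~\ref{lem:hyper} and $3r\leq r^3$,
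\[
\|G_i^{\leq\Lambda}\|_4\leq(3r)^\Lambda\|C_i\|_2\leq\delta^{-1/72}\|C_i\|_2,\qquad\text{while}\qquad\|G_i^{>\Lambda}\|_2\leq e^{-t\Lambda}\|C_i\|_2.
\]
Using H\"older's inequality, $1/4-1/72\geq1/5$, and $e^{-x}\leq x^{-2}$ for $x>0$, we get
\[
\sum_i|\tau(UQ_iG_i)|\leq\sum_i\Big(\|Q_i\|_{4/3}\|G_i^{\leq\Lambda}\|_4+\|Q_i\|_2\|G_i^{>\Lambda}\|_2\Big)\leq\Big(3\delta^{1/5}+\frac4{(t\Lambda)^2}\Big)I.
\]

\textbf{The commutator term.} By Cauchy--Schwarz and Theorem~\ref{thm:smooth},
\[
\sum_i\big|\tau\big(C_iU[U,G_i]\big)\big|\leq\sqrt I\Big(\sum_i\|[U,G_i]\|_2^2\Big)^{1/2}\leq\Big(2\delta^{1/4}+\frac5{(t\Lambda)^2}\Big)I.
\]

Summing \eqref{eq:key} over $i$ and recalling that $\mathcal E(t)\leq I$, we find
\[
\mathcal E(t)\leq\Big(\min\Big\{1,\frac9{2(t\Lambda)^2}\Big\}+\frac52\,\delta^{1/5}\Big)I.
\]
The integral of the minimum over $t\in(0,\infty)$ is $3\sqrt2/\Lambda$. Also $\delta^{1/5}\leq2^{-43\Lambda}\leq1/(43\Lambda)$. By \eqref{eq:integral},
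\[
\Var(W)\leq2\Big(3\sqrt2+\frac5{86}\Big)\frac I\Lambda\leq\frac{9I}\Lambda\leq\frac{2000\,I}{\log_r(1/\delta)}.\qedhere
\]
\end{proof}

\subsection{Consequences}

From now on $m=1$ unless stated otherwise, so that $E_0U=U$. We begin with the conjecture of Montanaro and Osborne.

\begin{corollary}[Quantum KKL theorem]\label{cor:kkl}
Every quantum Boolean function $U$ on $n\geq2$ qudits satisfies
\[
\max_{j\in[n]}\Inf_j(U)\geq\frac{\Var(U)\log_rn}{4000\,n}.
\]
\end{corollary}
\begin{proof}
Let $\delta$ be the largest influence. If $\delta=0$, then $\Var(U)=0$. If $\delta\geq n^{-1/2}$, the claim follows from $\Var(U)\leq1$ and $\log_rn\leq2\sqrt n$. Otherwise, Theorem~\ref{thm:main} and $\Inf(U)\leq n\delta$ give $\Var(U)\leq4000\,n\delta/\log_rn$.
\end{proof}

\begin{remark}\label{rem:tight}
The bound is optimal for every $r$, as the classical tribes function shows. Take $n=wr^w$ and split the coordinates of $\Z_r^n$ into $r^w$ blocks of size $w$. Let $U$ be diagonal, with entry $-1$ if some block is all zero and $+1$ otherwise. The value $+1$ has probability $(1-r^{-w})^{r^w}\in[1/4,1/e]$, so $\Var(U)\geq3/4$. Every influence is at most $4r^{-w}=4w/n\leq4\log_r(n)/n$.
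\end{remark}

Moving the influential qudits into the ancilla gives a statement about all quantum Boolean functions of small total influence.

\begin{corollary}\label{cor:junta}
Let $U$ be a quantum Boolean function and $\varepsilon\in(0,1]$. There is a set $J\subseteq[n]$ with $|J|\leq r^{2001\Inf(U)/\varepsilon}$ and $\Var(E_JU)\leq\varepsilon$.
\end{corollary}
\begin{proof}
We may assume that $I\triangleq\Inf(U)>0$. Let $\delta\triangleq r^{-2000I/\varepsilon}$ and $J\triangleq\{j:\Inf_j(U)>\delta\}$. Then $|J|\leq I/\delta\leq r^{2001I/\varepsilon}$, because $I\leq r^{I/\varepsilon}$. Now regard the qudits in $J$ as the ancilla. The influences of the other qudits do not change, and Theorem~\ref{thm:main} gives $\Var(E_JU)\leq\varepsilon$.
\end{proof}

Finally, the number of outcomes of the measurement plays no role.

\begin{corollary}\label{cor:pvm}
Let $\{P_a\}_a$ be a projective measurement on $n$ qudits, and let $I_j\triangleq\sum_a\Inf_j(P_a)$. If $I_j\leq\delta$ for all $j$, where $\delta\in(0,1)$, then
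\[
1-\sum_a\tau(P_a)^2\leq\frac{8006\sum_jI_j}{\log_r(1/\delta)}.
\]
\end{corollary}
\begin{proof}
Let $U\triangleq\sum_as_aP_a$, where the $s_a$ are independent uniform signs. This is a quantum Boolean function with $\Exp\Var(U)=1-\sum_a\tau(P_a)^2$ and $\Exp\Inf_j(U)=I_j$. Expanding the fourth moment of $\|\sum_as_ad_jP_a\|_2$ gives $\Exp[\Inf_j(U)^2]\leq3I_j^2\leq3\delta I_j$. So the probability that some influence of $U$ exceeds $\delta^{1/4}$ is at most $3\sqrt\delta\sum_jI_j$. On this event we use $\Var(U)\leq1$, and outside it we use Theorem~\ref{thm:main} with $\delta^{1/4}$. This gives
\[
\Exp\Var(U)\leq\Big(\frac{8000}{\log_r(1/\delta)}+3\sqrt\delta\Big)\sum_jI_j,
\]
and $\sqrt\delta\leq2/\log_r(1/\delta)$ completes the proof.
\end{proof}

\section{Counterexamples to Friedgut's and Talagrand's Theorems}

In this section $r=2$. Both examples use $N$ \emph{control} qubits, whose basis states we label by $x\in\{\pm1\}^N$, and a few \emph{target} qubits. They have the form
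\[
U=\sum_{x\in\{\pm1\}^N}|x\rangle\langle x|\otimes H_x,
\]
where each $H_x$ is a traceless Hermitian unitary on the targets. Thus $U$ is a quantum Boolean function with $\Var(U)=1$. Unlike a sign, $H_x$ can change by a very small amount when one bit of $x$ is flipped.

\begin{theorem}\label{thm:friedgut}
For every $N\geq2$ there is a traceless quantum Boolean function $U$ on $N+1$ qubits with $\Inf(U)\leq5$, such that $\|U-B\|_2^2\geq1-e^{-2}$ for every operator $B$ acting on at most $N/2$ qubits.
\end{theorem}
\begin{proof}
Use one target. Let $\alpha\triangleq2/\sqrt N$, $\theta(x)\triangleq\alpha\sum_jx_j$ and $H_x\triangleq\cos\theta(x)\,X+\sin\theta(x)\,Z$. Averaging $e^{i\theta(x)}$ over one bit removes that bit from $\theta$ and multiplies the result by $\cos\alpha$. Hence $\|E_RU\|_2^2=(\cos\alpha)^{2|R|}$ for every set $R$ of controls. In particular, each control has influence $\sin^2\alpha\leq4/N$. The target has influence $1$, so $\Inf(U)\leq5$.

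If $B$ acts on at most $N/2$ qubits, then $B=E_RB$ for some set $R$ of at least $N/2$ controls. Since $E_R$ is an orthogonal projection and $0\leq\cos\alpha\leq e^{-\alpha^2/2}$,
\[
\|U-B\|_2^2\geq1-\|E_RU\|_2^2\geq1-e^{-\alpha^2N/2}=1-e^{-2}.\qedhere
\]
\end{proof}

In this example, tracing out the target leaves the zero operator, as Corollary~\ref{cor:junta} predicts. The example also shows that $\Var(E_0U)$ cannot be replaced by $\Var(U)$ in Theorem~\ref{thm:main} when $m>1$: take the target as the ancilla.

The target above has influence $1$. To violate Talagrand's inequality, we spread this influence over many targets.

\begin{theorem}\label{thm:talagrand}
For every $\varepsilon>0$ there is a traceless quantum Boolean function $U$ on qubits with
\[
\sum_j\frac{\Inf_j(U)}{\ln(e/\Inf_j(U))}\leq\varepsilon,
\]
where a term with zero influence is read as $0$.
\end{theorem}
\begin{proof}
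Use $K\geq3$ targets, indexed by $\Z_K$. Let $Z_a$ be the Pauli operator $Z$ on target $a$, and let $S_a$ swap targets $a$ and $a+1$. For an integer $a$ and $\varphi\in[0,1]$, define
\[
H(a+\varphi)\triangleq e^{i\pi\varphi S_a/2}\,Z_a\,e^{-i\pi\varphi S_a/2}.
\]
At $\varphi=1$ this equals $Z_{a+1}$, so $H$ is a well-defined $K$-periodic function on the real line. Its values are traceless Hermitian unitaries, and it is $\pi$-Lipschitz in the operator norm. Let $H_x\triangleq H(s(x))$, where $s(x)\triangleq KN^{-1/2}\sum_jx_j$.

Flipping one bit changes $s(x)$ by $2K/\sqrt N$. The derivative of $U$ in a control is half of the resulting difference, so each control has influence at most $\pi^2K^2/N$.

The operator $H_x$ acts trivially on target $a$ unless $s(x)\in(a-1,a+1)$ modulo $K$. The influence of this target is therefore at most the probability of that event. As $N\to\infty$, the variable $s(x)/K$ converges in distribution to a standard Gaussian. Modulo $1$, a standard Gaussian has density at most $1+(2\pi)^{-1/2}<1.4$. So for fixed $K$ and all large $N$, each target has influence at most $3/K$.

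The function $y\mapsto y/\ln(e/y)$ is increasing on $(0,1]$. For large $N$, the sum in the statement is thus at most
\[
\frac3{\ln(eK/3)}+\frac{\pi^2K^2}{\ln\big(eN/(\pi^2K^2)\big)}.
\]
Choose $K$ so that the first term is at most $\varepsilon/2$, and then choose $N$ so that the second is too.
\end{proof}

\end{document}
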